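\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\zr}[1]{{\llbracket #1\rrbracket}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
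\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\E}{\mathbb{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Lossless Dimension Expanders over Every Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dimension expander of degree $d$ is a family of $d$ linear maps on $\F^n$ whose images of any small subspace span a much larger one. It is \emph{lossless} if the dimension grows by a factor close to $d$. Forbes and Guruswami obtained expansion $\Omega(\sqrt d)$ over fields of size $\poly(n)$, and Guruswami, Resch and Xing obtained lossless expansion over fields of size $\Omega(n)$. Over a fixed finite field such as $\F_2$, even expansion $\Omega(d)$ had not been achieved explicitly for large constant $d$.

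We construct explicit lossless dimension expanders over \emph{every} field. For an absolute constant $c>0$, every large $d$ and every $n\ge\poly(d)$, we give $d$ linear maps $A_i:\F^n\to\F^n$ such that every subspace $V\subseteq\F^n$ satisfies
\[
  \dim\sum_i A_i(V)\ \ge\ (1-d^{-c})\cdot\min\{d\cdot\dim V,\ n\}\;.
\]
The matrices depend on $\F$ only through its characteristic.

The construction applies a rank condenser and then packs the outputs of all of its seeds almost independently into one space. Both steps combine a constant-size Vandermonde gadget with a family of order-preserving maps of a discrete circle. We obtain these maps from the classical spectral gap of Hecke operators.
\end{abstract}

\tableofcontents

\section{Introduction}

Many objects in the theory of pseudorandomness have linear-algebraic counterparts, in which sets become subspaces and cardinality becomes dimension. Expander graphs correspond to \emph{dimension expanders}, which are small families of linear maps that jointly enlarge every small subspace. Condensers correspond to \emph{rank condensers}, which shrink the ambient space while nearly preserving the dimension of every small subspace. Random maps give excellent examples of both over any finite field, and the problem is to match them explicitly.

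Over large fields this problem is fairly well understood. Forbes and Guruswami~\cite{FG15} built dimension expanders from the subspace designs of Guruswami and Kopparty~\cite{GK16}. They asked whether the expansion could be made lossless, meaning nearly equal to the number of maps, and whether their logarithmic losses over small fields could be reduced. Guruswami, Resch and Xing~\cite{GRX21} answered the first question when $|\F|\ge\Omega(n)$. These constructions view a vector as a polynomial of degree growing with $n$, and the field must grow accordingly. Over a fixed finite field, the only route to constant degree that we know of has been the monotone expanders of Bourgain and Yehudayoff~\cite{BY13}, whose guarantee is far from lossless.

In this work we remove the restriction on the field. Our expanders are lossless over every field, and they remain so until the image nearly fills the output space. The main idea is to view a vector as a polynomial of \emph{constant} degree whose coefficients are long vectors. Order-preserving maps spread out the leading coordinates of these coefficients, so that few of them meet in any one position. A Vandermonde matrix of constant size then separates those that do meet. This needs only a field of constant size, and such a field can be simulated over the prime field without harming losslessness. The one deep result that we use is the spectral gap of the Hecke operators for $\SL_2(\Z)$.

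\paragraph{Organization:} Sections~\ref{sec:overview-cond} and~\ref{sec:overview-exp} give the definitions, discuss earlier work, and state our results informally. After fixing notation in Section~\ref{sec:notation}, we construct the order-preserving maps in Section~\ref{sec:monotone} and our two linear-algebraic components in Section~\ref{sec:components}. Section~\ref{sec:expanders} composes these components over fields of size $\poly(d)$. Section~\ref{sec:small} passes to arbitrary fields and proves the main theorem.

\section{Rank Condensers and Subspace Packers}\label{sec:overview-cond}

\subsection{Rank Condensers}

The lossy rank condensers of \cite{FG15} require one good map for each subspace. A lossless expander cannot afford to waste maps, so we use an averaged form of their definition.

\begin{definition}
Matrices $E_0,\ldots,E_{D-1}\in\F^{m\times N}$ form an \textbf{average $(\le r,\eps)$-rank condenser with $D$ seeds} if every subspace $V\subseteq\F^N$ with $\dim V\le r$ satisfies
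\[
  \frac1D\sum_{b}\dim E_b(V)\ge(1-\eps)\dim V\;.
\]
\end{definition}

We need $r=\Omega(N)$, and we need $D$ to be nearly linear in the compression factor $N/m$. Over fields of size $\poly(N)$, the folded Wronskian has both properties~\cite{GK16,FG15}. Several works construct condensers, or the equivalent subspace designs, over smaller fields, but they address other regimes. Guruswami, Xing and Yuan~\cite{GXY18} lose a factor logarithmic in $N$. Goyal, Guruswami and Hsieh~\cite{GGH26} need $m$ exponential in $r^2$. Guo, Raj, Shangguan and Zhang~\cite{GRSZ26} and Cohen, Doron and Goldgraber~\cite{CDG26} focus on the case $m=r$, with a number of seeds that grows with $N$.

\subsection{Subspace Packers}

A condenser turns $V$ into $D$ subspaces of $\F^m$, which may overlap arbitrarily. Placing each in its own block makes them independent, but multiplies the ambient dimension by $D$ and so undoes the compression. The next object does nearly the same job in less room.

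\begin{definition}
Matrices $P_{a,j}\in\F^{n\times m}$, for $0\le a<B$ and $0\le j<\Delta$, form an \textbf{$(s,\eps)$-subspace packer with $B$ inputs and degree $\Delta$} if all subspaces $V_0,\ldots,V_{B-1}\subseteq\F^m$ with $\sum_a\dim V_a\le s$ satisfy
\[
  \dim\sum_{a,j}P_{a,j}(V_a)\ge(1-\eps)\,\Delta\sum_a\dim V_a\;.
\]
\end{definition}

For $\Delta=1$ this is essentially the statement that the images of the maps form a strong subspace design. Allowing $\Delta>1$ costs nothing in our application, since the additional maps contribute their full share of dimension.

\subsection{Our Results}

We construct both objects over fields whose size does not depend on the ambient dimension.

\begin{proposition*}[Informal version of Propositions~\ref{res:packer} and~\ref{res:condenser}]
Let $h$ be a large integer, and let $\delta$ be any fixed inverse polynomial in $h$.
\begin{enumerate}
\item For $B\ge\poly(h)$ and $|\F|\ge\poly(B)$, there is an explicit $(\delta Bm,3/h)$-subspace packer with $B$ inputs from $\F^m$, degree $h^4$, and output dimension $(1+O(1/h))\,\delta h^4Bm$.
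\item For $|\F|\ge\poly(h,D)$, there is an explicit average $(\le\delta N,\frac2h+\frac1{\delta D})$-rank condenser on $\F^N$ with $D$ seeds and output dimension $O(\delta h^6N)$.
\end{enumerate}
\end{proposition*}

It is important that the overheads $h^4$ and $h^6$ do not depend on $\delta$.

Both constructions start from an observation of Dvir and Shpilka~\cite{DS11}: an $r$-dimensional subspace has exactly $r$ leading coordinates, and an order-preserving map carries leading coordinates to leading coordinates. Given $B$ subspaces of average relative dimension $\delta$, we use such maps to distribute their leading coordinates almost evenly. Each position then receives only about a $\delta$ fraction of the subspaces, so short Vandermonde vectors suffice to separate them. This gives the packer. The same Vandermonde vectors occur as the leading coefficients of a folded Wronskian of vector-valued polynomials, and this gives the condenser.

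\section{Dimension Expanders}\label{sec:overview-exp}

The following notion is due to Barak, Impagliazzo, Shpilka and Wigderson~\cite{BISW04}.

\begin{definition}
Matrices $A_1,\ldots,A_d\in\F^{n\times n}$ form an \textbf{$(\eps,\alpha)$-dimension expander of degree $d$} if $\dim\sum_iA_i(V)\ge\alpha\dim V$ for every subspace $V\subseteq\F^n$ with $\dim V\le\eps n$.
\end{definition}

Trivially $\dim\sum_iA_i(V)\le\min\{d\dim V,n\}$. Random matrices come close to this bound, as degree $\alpha+\frac1{1-\alpha\eps}+O(1)$ suffices for them~\cite{FG15}. Sharp existential results are given by Reineke~\cite{Rei22} and by Jezernik and Reineke~\cite{JR26}.

\subsection{Previous Constructions}

Lubotzky and Zelmanov~\cite{LZ08} gave constant-degree dimension expanders in characteristic zero. Over finite fields there have been two approaches.

\smallskip\noindent{\bf Subspace Designs:} This approach gives strong expansion, but over growing fields.

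\begin{theorem*}[Forbes and Guruswami~\cite{FG15}]
Let $0<\eps\le\eta<1$ be constants and let $|\F|\ge\poly(n)$. Then $\F^n$ has an explicit $(\eps,\eta/\eps)$-dimension expander of degree $O\bigl(\frac1{\eps^2(1-\eta)^2}\bigr)$.
\end{theorem*}

\begin{theorem*}[Guruswami, Resch and Xing~\cite{GRX21}]
Let $\F$ be a finite field and $\gamma>0$. If $|\F|\ge\Omega(n)$, there is an explicit $(\frac{1-\gamma}d,(1-\gamma)d)$-dimension expander of degree $d=O_\gamma(1)$. If $|\F|\ge n^\gamma$, there is an explicit $(\Omega(\frac1{\gamma d}),\Omega(\gamma d))$-dimension expander of degree $d=O_\gamma(1)$.
\end{theorem*}

The latter theorem is the closest earlier result to ours. Over a fixed finite field, this approach has given expanders whose degree grows roughly logarithmically with $n$~\cite{FG15,GXY18}.

\smallskip\noindent{\bf Monotone Expanders:} A bipartite expander whose edges split into $d$ order-preserving partial matchings gives a dimension expander of degree $d$ over any field~\cite{DS11,DW10}. Bourgain and Yehudayoff constructed such graphs from the M\"obius action of $\SL_2(\R)$.

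\begin{theorem*}[Bourgain and Yehudayoff~\cite{BY13}]
Over every field there are explicit $(1/2,1+\Omega(1))$-dimension expanders of degree $O(1)$.
\end{theorem*}

Taking products of these maps gives expansion $d^\gamma$ at degree $d$, for a small constant $\gamma>0$. We know of no better explicit tradeoff at constant degree over a fixed finite field.

\subsection{Our Work}

We come within a factor $1-d^{-c}$ of the trivial upper bound, for all subspaces and over all fields. The input space may even be somewhat larger than the output space.

\begin{theorem}[Main Theorem]\label{res:main}
There are absolute constants $c>0$ and $C_0$ such that the following holds. Let $\F$ be any field, and let $d\ge C_0$, $n\ge d^{C_0}$ and $N\le d^cn$. Then there are explicit matrices $A_1,\ldots,A_d\in\F^{n\times N}$ such that every subspace $V\subseteq\F^N$ satisfies
\[
  \dim\sum_{i=1}^dA_i(V)\ge(1-d^{-c})\cdot\min\{d\cdot\dim V,\ n\}\;.
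\]
The matrices have entries in the prime field, and depend on $\F$ only through its characteristic.
\end{theorem}

Taking $N=n$ gives $(\frac1d,(1-\gamma)d)$-dimension expanders for every $d\ge\poly(1/\gamma)$. This is the lossless guarantee of \cite{GRX21} with no assumption on the field. In the parameters of \cite{FG15} it reads as follows.

\begin{corollary}\label{res:main-cor}
Let $\F$ be any field, let $0<\eps\le\eta<1$ be constants, and put $\alpha=\eta/\eps$. For all large $n$, the space $\F^n$ has an explicit $(\eps,\alpha)$-dimension expander of degree
\[
  \alpha+O(\alpha^{1-c})+O\bigl((1-\eta)^{-1/c}\bigr)\;.
\]
\end{corollary}

The leading term $\alpha$ is optimal. The constant $c$ is small and we have not optimized it. In particular, we do not claim better lower-order terms than earlier constructions achieve over large fields.

Forbes and Guruswami first tensor and then condense, and their analysis uses only one seed of the condenser. We condense first and then pack, so that every seed contributes. With $D$ seeds and error $O(1/h)$, our condenser divides the ambient dimension by about $D/h^7$. The packer then multiplies it by about $\delta h^4D$. For $\delta=h^{-13}$ the composition shrinks the ambient space by a factor of about $h^2$. This slack pays for simulating an extension field of degree $O(\log h)$.

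\section{Notation}\label{sec:notation}

We write $\zr n=\{0,\ldots,n-1\}$ and $\Z_n=\Z/n\Z$. Coordinates are indexed from zero, and $e_x$ denotes a standard basis vector. The \emph{order} of a nonzero field element is its multiplicative order, which may be infinite. A construction is \emph{explicit} if a deterministic algorithm outputs all of its matrices using a number of bit operations and field operations polynomial in their number and dimensions. Numerical inputs to algorithms are rational.

Throughout, $h$ is an integer that exceeds a suitable absolute constant, and $k:=h^3$. For an integer $m\ge h$ we put
\[
  m':=\ceil{(1+4/h)m}\le(1+5/h)m\;.
\]
Constants hidden by $O(\cdot)$ and $\Theta(\cdot)$ are absolute unless a subscript indicates otherwise.

\section{Constructions of Order-Preserving Maps}\label{sec:monotone}

The maps in a monotone expander are partial, and they may discard a constant fraction of a set. For a lossless construction we need total maps that spread every set almost uniformly over a range only slightly larger than the domain. An increasing map into such a range cannot move any point very far, so we allow the range to wrap around.

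\begin{definition}
A \textbf{circular map} on $\zr m$ is a strictly increasing function $g:\zr m\to\Z$ with $0\le g(0)<m'$ and $g(m-1)<g(0)+m'$. We write $\bar g:\zr m\to\Z_{m'}$ for its reduction modulo $m'$.
\end{definition}

Note that $g$ takes values in $\zr{2m'}$ and that $\bar g$ is injective.

Like Bourgain and Yehudayoff~\cite{BY13}, we obtain our maps by discretizing an action of $\SL_2(\R)$. Their restricted spectral gap, generalized by Boutonnet, Ioana and Salehi Golsefidy~\cite{BISG17}, is closely related to Proposition~\ref{res:cont-mixing} below. We need a sharp main term and effective bounds, and Hecke operators provide both directly. Their use for producing spectral gaps goes back to the work of Drinfeld~\cite{Dri84} and of Lubotzky, Phillips and Sarnak~\cite{LPS86} on the sphere.

\subsection{Mixing from Hecke Operators}

Let $G=\SL_2(\R)$ and $\Gamma=\SL_2(\Z)$. Normalize the Haar measure $\vol$ on $G$ so that $\Gamma\backslash G$ has volume one. For a prime $p$, let
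\[
  \cH_p:=\{M/\sqrt p\ :\ M\in\Z^{2\times2},\ \det M=p\}\subseteq G\;.
\]
This set is a union of $p+1$ cosets of the form $\Gamma M$. The normalized Hecke operator on $L^2(\Gamma\backslash G)$ is
\[
  (\mathrm T_p\Phi)(\Gamma g):=\frac1{p+1}\sum_{M\in\Gamma\backslash\cH_p}\Phi(\Gamma Mg)\;.
\]
We use the following known bound.

\begin{theorem}[see Clozel, Oh and Ullmo~\cite{COU01} and Goldstein and Mayer~\cite{GM03}]\label{res:hecke}
For every prime $p$ and every $\Phi\in L^2(\Gamma\backslash G)$,
\[
  \Bigl\|\mathrm T_p\Phi-\int_{\Gamma\backslash G}\Phi\Bigr\|_2\le O(p^{-1/4})\cdot\|\Phi\|_2\;.
\]
\end{theorem}

The bound in fact holds with any exponent above $-\frac12+\frac7{64}$, by the estimate of Kim and Sarnak~\cite{KS03} towards the Ramanujan conjecture. Any fixed negative exponent would do for our purposes.

For $\rho>0$ let $\Omega_\rho:=\{g\in G:\|g\|\le\exp(\rho/2)\}$, where $\|\cdot\|$ is the operator norm. This set is compact, closed under inverses, and invariant under multiplication by rotations on either side. Also $\Omega_\rho\Omega_\sigma\subseteq\Omega_{\rho+\sigma}$. As $\Omega_\rho$ is the preimage in $G$ of a disc of radius $\rho$ in the hyperbolic plane, $v(\rho):=\vol\Omega_\rho$ is a constant multiple of $\sinh^2(\rho/2)$. We first restate Theorem~\ref{res:hecke} for subsets of $G$.

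\begin{lemma}\label{res:unfold}
For all measurable $X,Y\subseteq\Omega_1$,
\[
  \Bigl|\frac1{p+1}\sum_{M\in\cH_p}\vol(X\cap M^{-1}Y)-\vol X\cdot\vol Y\Bigr|\le O(p^{-1/4})\sqrt{\vol X\cdot\vol Y}\;.
\]
\end{lemma}
\begin{proof}
Put $\Phi_X(\Gamma g):=\sum_{\gamma\in\Gamma}1_X(\gamma g)$, so that $\int\Phi_X=\vol X$. If $\gamma g$ and $\gamma'g$ both lie in $X$, then $\gamma'\gamma^{-1}$ lies in the finite set $\Gamma\cap\Omega_2$. Hence $\Phi_X\le O(1)$ pointwise, and $\|\Phi_X\|_2^2\le O(\vol X)$. The same holds for $Y$. Since $(p+1)(\mathrm T_p\Phi_Y)(\Gamma g)=\sum_{M\in\cH_p}1_Y(Mg)$, unfolding gives
\[
  \langle\mathrm T_p\Phi_Y,\Phi_X\rangle=\int_X(\mathrm T_p\Phi_Y)(\Gamma g)\,dg=\frac1{p+1}\sum_{M\in\cH_p}\vol(X\cap M^{-1}Y)\;.
\]
Now apply Theorem~\ref{res:hecke} and the Cauchy--Schwarz inequality.
\end{proof}

Identify $\theta\in\R/\Z$ with the ray through $u_\theta=(\cos2\pi\theta,\sin2\pi\theta)$. Each $g\in G$ then acts on $\R/\Z$ as an orientation-preserving diffeomorphism, with derivative $\|gu_\theta\|^{-2}$ at $\theta$. For $g\in\Omega_\rho$ this derivative lies between $\exp(-\rho)$ and $\exp(\rho)$. We write $|I|$ for the Lebesgue measure of $I\subseteq\R/\Z$. We keep only those elements of $\cH_p$ that are nearly rotations.

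\begin{construction}\label{con:hecke}
Let $p\ge h^{16}$ be prime. Define $\rho$ by $2\sinh(\rho/2)=1/h$, so that $\frac1{2h}\le\rho\le\frac1h$. Let $\cS:=\cH_p\cap\Omega_\rho$. Up to the scalar $\sqrt p$, this is the set of integer matrices of determinant $p$ whose squared entries sum to at most $(2+h^{-2})p$.
\end{construction}

\begin{proposition}\label{res:cont-mixing}
In Construction~\ref{con:hecke} the set $\cS$ is nonempty, and all measurable $I,J\subseteq\R/\Z$ satisfy
\[
  \E_{M\in\cS}|I\cap M^{-1}J|\le(1+O(1/h))\,|I||J|+O(h^3p^{-1/4})\sqrt{|I||J|}\;.
\]
\end{proposition}
\begin{proof}
Let $\sigma:=\rho/h$. Then $v(\rho)=\Theta(h^{-2})$, $v(\sigma)=\Theta(h^{-4})$, and $v(\rho\pm\sigma)=(1\pm O(1/h))v(\rho)$.

We first bound $|\cS|$ from below. Apply Lemma~\ref{res:unfold} with $X=\Omega_\sigma$ and $Y=\Omega_{\rho-\sigma}$. Each term of the sum is at most $v(\sigma)$, and it vanishes unless $M\in\Omega_{\rho-\sigma}\Omega_\sigma\subseteq\Omega_\rho$. Dividing by $v(\sigma)$ gives
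\begin{equation}\label{eq:size}
  \frac{|\cS|}{p+1}\ge v(\rho-\sigma)\bigl(1-O(h^3p^{-1/4})\bigr)\ge(1-O(1/h))\,v(\rho)\;.
\end{equation}

Next take $X=\{g\in\Omega_\sigma:g\cdot0\in I\}$ and $Y=\{g\in\Omega_{\rho+\sigma}:g\cdot0\in J\}$, where $0\in\R/\Z$. Invariance under rotations gives $\vol X=v(\sigma)|I|$ and $\vol Y=v(\rho+\sigma)|J|$. For $M\in\cS$ we have $M\Omega_\sigma\subseteq\Omega_{\rho+\sigma}$, and therefore $\vol(X\cap M^{-1}Y)=v(\sigma)\,|I\cap M^{-1}J|$. Apply Lemma~\ref{res:unfold}, drop the nonnegative terms with $M\notin\cS$, and divide by $v(\sigma)$. This gives
\[
  \frac1{p+1}\sum_{M\in\cS}|I\cap M^{-1}J|\le v(\rho+\sigma)|I||J|+O(hp^{-1/4})\sqrt{|I||J|}\;.
\]
Dividing by \eqref{eq:size} completes the proof.
\end{proof}

These maps distort lengths very little, so they can be rounded to injections.

\begin{proposition}\label{res:disc-mixing}
Let $m\ge h$ and $0<\lambda\le1$. In time $\poly(m,1/\lambda)$ one can construct a nonempty list $\cG$ of $\poly(h,1/\lambda)$ circular maps on $\zr m$ such that all $S\subseteq\zr m$ and $T\subseteq\Z_{m'}$ satisfy
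\[
  \E_{g\in\cG}|S\cap\bar g^{-1}(T)|\le(1+O(1/h))\frac{|S||T|}m+\lambda\sqrt{|S||T|}\;.
\]
\end{proposition}
\begin{proof}
Let $p$ be the least prime with $p\ge h^{16}\lambda^{-4}$. The integer matrices in Construction~\ref{con:hecke} have entries of absolute value at most $2\sqrt p$, so $\cS$ can be listed by exhaustive search.

For $M\in\cS$, let $f:\R\to\R$ be a lift of the action of $M$. Thus $f(\theta+1)=f(\theta)+1$ and $\exp(-1/h)\le f'\le\exp(1/h)$. For $x\in\zr m$ compute a rational $\xi_x$ within $1/h$ of $m'f(x/m)$, and put $\xi_m:=\xi_0+m'$. For every $x\in\zr m$,
\[
  \xi_{x+1}-\xi_x\ge(1+4/h)(1-1/h)-2/h\ge1\;.
\]
So $g(x):=\floor{\xi_x}$ is strictly increasing, and $g(m-1)<g(0)+m'$. After adding an integer to $f$ and the corresponding multiple of $m'$ to every $\xi_x$, we also have $0\le g(0)<m'$. Let $\cG$ contain this circular map for each $M\in\cS$.

Given $S$ and $T$, define subsets of $\R/\Z$ by
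\[
  I:=\bigcup_{x\in S}\Bigl[\frac xm,\frac{x+1/h}m\Bigr)\;,\qquad
  J:=\bigcup_{y\in T}\Bigl[\frac{y-1/h}{m'},\frac{y+1+3/h}{m'}\Bigr]\;.
\]
Then $|I|=|S|/(hm)$ and $|J|\le|T|/m$. Along the arc of $I$ that starts at $x/m$, the function $m'f$ increases by at most $2/h$, so it stays in $[g(x)-1/h,\ g(x)+1+3/h]$. Hence if $\bar g(x)\in T$, then $M$ maps this whole arc into $J$. It follows that $|S\cap\bar g^{-1}(T)|\le hm\,|I\cap M^{-1}J|$. Proposition~\ref{res:cont-mixing} now gives the claimed main term, with error $O(h^{7/2}p^{-1/4})\sqrt{|S||T|}\le\lambda\sqrt{|S||T|}$.
\end{proof}

\subsection{Spreading Many Sets at Once}

We now wish to spread $B$ arbitrary sets of average density $\delta$ evenly around the circle. Applying all of $\cG$ to every set would do this, but it would take $\poly(h/\delta)$ maps per set. We can afford only a fixed power of $h$. We therefore give each set its own small sample of $\cG$, chosen with bounded independence as in~\cite{BR94}. Selecting the edges of an expander with a sampler is a device from the construction of extractors for high min-entropy~\cite{GW97,RVW02}. Combining a weak expander with a constant-size gadget is also how lossless expander graphs are built in~\cite{CRVW02,CRT23,Gol24}.

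\begin{proposition}\label{res:spread}
There is an absolute constant $\kappa>0$ such that for every integer $C\ge1$ there is an integer $C'>C$ with the following property. Let $h\ge C'$, $h^{-C}\le\delta\le1$, $B\ge h^{C'}$ and $m\ge h$, and put
\[
  t:=\ceil{(1+\kappa/h)\,\delta kB}\;.
\]
In time $\poly(m,B)$ one can construct circular maps $g_{a,i}$ on $\zr m$, for $a\in\zr B$ and $i\in\zr k$, such that the following holds. If $S_0,\ldots,S_{B-1}\subseteq\zr m$ have total size $s\le\delta Bm$, then the loads
\[
  \mu(y):=|\{(a,i):y\in\bar g_{a,i}(S_a)\}|
\]
satisfy
\[
  \sum_{y\in\Z_{m'}}\min\{\mu(y),t\}\ge(1-2/h)\,ks\;.
\]
\end{proposition}
\begin{proof}
\underline{Construction:} Take $\cG$ from Proposition~\ref{res:disc-mixing} with $\lambda:=h^{-C-1}\le\delta/h$. Let $Q$ be the least prime with $Q\ge k|\cG|$, so that $Q\le h^{O(C)}$. Let $(g^{(b)})_{b\in\F_Q}$ run cyclically through $\cG$. Each member of $\cG$ is used at most $(1+1/h)Q/|\cG|$ times.

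Fix an even integer $w$, depending only on $C$, such that $h^{w/4}\ge hQ/\delta$. Take $C'$ large enough that $Q^w\le h^{C'}\le B$. Let $\psi_0,\ldots,\psi_{B-1}$ run cyclically through the $Q^w$ polynomials over $\F_Q$ of degree less than $w$. Each polynomial is used at most $2B/Q^w$ times. Regard $\zr k$ as a subset of $\F_Q$, and set
\[
  g_{a,i}:=g^{(\psi_a(i))}\;.
\]

\underline{Sampling:} Fix $T\subseteq\Z_{m'}$. For $x\in\zr m$ let $u(x):=\Pr_{b\in\F_Q}[\bar g^{(b)}(x)\in T]$. Call a pair $(a,x)$ \emph{exceptional} if
\[
  |\{i:\bar g_{a,i}(x)\in T\}|>(u(x)+1/h)\,k\;.
\]
Fix $x$, and let $\psi$ be a uniformly random polynomial of degree less than $w$. The indicators of the $k$ events $\bar g^{(\psi(i))}(x)\in T$ are $w$-wise independent, each with mean $u(x)$. Expand the $w$-th central moment of their sum. Every term in which some index occurs exactly once vanishes. There are $O_w(k^{w/2})$ other terms, each of absolute value at most one. By Markov's inequality, the sum exceeds its mean by more than $k/h$ with probability at most $O_w(k^{w/2})\cdot(h/k)^w=O_w(h^{-w/2})$.

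Thus, if $C'$ and hence $h$ is large in terms of $w$, each $x$ lies in at most $h^{-w/4}B\le\delta B/(hQ)$ exceptional pairs. An $x$ with $u(x)=0$ lies in none. Since each $\bar g^{(b)}$ is injective, at most $Q|T|$ values of $x$ have $u(x)>0$. So there are at most $\delta B|T|/h$ exceptional pairs in total, and
\begin{equation}\label{eq:load}
  \sum_{y\in T}\mu(y)=\sum_a\sum_{x\in S_a}|\{i:\bar g_{a,i}(x)\in T\}|
  \le k\sum_a\sum_{x\in S_a}u(x)+\frac{ks}h+\frac{\delta kB|T|}h\;.
\end{equation}

\underline{Mixing:} For each $a$, Proposition~\ref{res:disc-mixing} and the AM--GM inequality give
\begin{align*}
  \sum_{x\in S_a}u(x)
  &\le(1+O(1/h))\frac{|S_a||T|}m+2\lambda\sqrt{|S_a||T|}\\
  &\le(1+O(1/h))\frac{|S_a||T|}m+\frac{|S_a|}h+h\lambda^2|T|\;.
\end{align*}
Sum this over $a$, using $s\le\delta Bm$ and $h\lambda^2\le\delta/h$, and substitute into \eqref{eq:load}. For a suitable absolute constant $\kappa$ we obtain
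\[
  \sum_{y\in T}\mu(y)\le(1+\kappa/h)\,\delta kB|T|+\frac{2ks}h\le t|T|+\frac{2ks}h\;.
\]
Finally take $T=\{y:\mu(y)>t\}$. Since $\sum_y\mu(y)=ks$, we conclude that
\[
  \sum_y\min\{\mu(y),t\}=ks-\sum_{y\in T}(\mu(y)-t)\ge(1-2/h)\,ks\;.\qedhere
\]
\end{proof}

In this setting $\delta kB\ge h$, so the rounding in the definition of $t$ is harmless:
\begin{equation}\label{eq:t}
  \delta kB\le t\le\Bigl(1+\frac{\kappa+1}h\Bigr)\delta kB\le2\delta kB\;.
\end{equation}

\section{Constructions of Subspace Packers and Rank Condensers}\label{sec:components}

Both analyses in this section have two steps. We bound the rank of a polynomial matrix by examining leading terms, and we then show that most evaluations retain most of that rank.

\subsection{Leading Terms and Evaluations}

For nonzero $v\in\F^m$, let $\deg v$ be the largest index of a nonzero coordinate. For a subspace $V$, let $\deg V:=\{\deg v:0\ne v\in V\}$. Gaussian elimination shows that $|\deg V|=\dim V$.

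\begin{construction}
For a circular map $g$ on $\zr m$, let $U_g\in\{0,1\}^{2m'\times m}$ be the matrix of $e_x\mapsto e_{g(x)}$. Let
\[
  Z_g(z):=[\,\mathrm I_{m'}\mid z\mathrm I_{m'}\,]\cdot U_g\in\F[z]^{m'\times m}\;.
\]
For $\beta\in\F$, let $\nu_t(\beta):=(1,\beta,\ldots,\beta^{t-1})\in\F^t$.
\end{construction}

Thus $Z_g(z)$ moves coordinates according to $\bar g$, and multiplies those that wrap around by $z$. The variable $z$ lets us recover the linear order that wrapping around would otherwise destroy.

\begin{lemma}\label{res:leading}
Let $t\ge1$. For $\iota$ in a finite index set, let $g_\iota$ be circular maps on $\zr m$, let $V_\iota\subseteq\F^m$ be subspaces, and let $\beta_\iota\in\F$ be distinct. Put
\[
  \mu(y):=|\{\iota:y\in\bar g_\iota(\deg V_\iota)\}|\;,\qquad R:=\sum_{y\in\Z_{m'}}\min\{\mu(y),t\}\;.
\]
Then, as $\iota$ ranges over the index set and $v$ ranges over $V_\iota$,
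\begin{enumerate}
\item the vectors $\nu_t(\beta_\iota)\otimes Z_{g_\iota}(z)v$ have rank at least $R$ over $\F(z)$, and
\item the vectors $\nu_t(\beta_\iota)\otimes U_{g_\iota}v$ have rank at least $R$ over $\F$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $y$, choose $\min\{\mu(y),t\}$ distinct indices $\iota$ counted by $\mu(y)$. For each chosen pair $(y,\iota)$, fix a nonzero $v_{y,\iota}\in V_\iota$ with $\bar g_\iota(\deg v_{y,\iota})=y$. We show that the $R$ vectors $\nu_t(\beta_\iota)\otimes Z_{g_\iota}(z)v_{y,\iota}$ are independent over $\F(z)$.

Identify $\F[z]^{m'}$ with $\F[Y]$ by $z^je_y\mapsto Y^{jm'+y}$, for $y\in\zr{m'}$. Then $Z_g(z)v$ becomes $\sum_xv_xY^{g(x)}$, which has degree $g(\deg v)$ because $g$ is increasing. So the vector chosen for $(y,\iota)$ becomes an element of $\F[Y]^t$ whose degree is congruent to $y$ modulo $m'$ and whose leading coefficient is a nonzero multiple of $\nu_t(\beta_\iota)$. Both properties survive multiplication by a nonzero polynomial in $z=Y^{m'}$.

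Consider a nontrivial $\F[z]$-linear combination of the chosen vectors. Its summands of highest degree all belong to the same $y$. Their leading coefficients are therefore nonzero multiples of at most $t$ Vandermonde vectors with distinct nodes, and these cannot cancel. This proves the first claim.

The matrix $\mathrm I_t\otimes[\,\mathrm I_{m'}\mid z\mathrm I_{m'}\,]$ sends the vectors in the second claim to those in the first. It preserves linear relations, so the second claim follows.
\end{proof}

The next lemma is the multiplicity argument of Guruswami and Kopparty~\cite{GK16}.

\begin{lemma}\label{res:evaluate}
Let $M(z)$ be a matrix over $\F[z]$ with entries of degree at most $e$ and with rank $R$ over $\F(z)$. For every nonempty finite $\Lambda\subseteq\F$,
\[
  \E_{\zeta\in\Lambda}\rank M(\zeta)\ge(1-e/|\Lambda|)\,R\;.
\]
\end{lemma}
\begin{proof}
Let $M_0(z)$ be a nonsingular $R\times R$ submatrix. If $\rank M(\zeta)=R-j$, then the kernel of $M_0(\zeta)$ has dimension at least $j$. After invertible column operations over $\F$, some $j$ columns of $M_0(z)$ are divisible by $z-\zeta$. So $(z-\zeta)^j$ divides $\det M_0(z)$, which is nonzero and has degree at most $eR$. Hence $\sum_{\zeta\in\Lambda}(R-\rank M(\zeta))\le eR$.
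\end{proof}

\subsection{Subspace Packers}

The packer uses the first part of Lemma~\ref{res:leading}, with one output block for each of $h$ values of $z$.

\begin{proposition}\label{res:packer}
There is an absolute constant $\kappa'>0$ such that the following holds. Let $h,\delta,B,m$ be as in Proposition~\ref{res:spread}, and let $\omega\in\F$ have order at least $kB$. Given $\omega$, there is an explicit $(\delta Bm,3/h)$-subspace packer with $B$ inputs from $\F^m$, degree $h^4$, and output dimension at most $(1+\kappa'/h)\,\delta h^4Bm$.
\end{proposition}
\begin{proof}
Take $t$ and the maps $g_{a,i}$ from Proposition~\ref{res:spread}. For $a\in\zr B$ and $(i,j)\in\zr k\times\zr h$, define
\[
  P_{a,(i,j)}\,v:=e_j\otimes\nu_t(\omega^{ak+i})\otimes Z_{g_{a,i}}(\omega^j)\,v\ \in\ \F^h\otimes\F^t\otimes\F^{m'}\;.
\]
The degree is $kh=h^4$. The output dimension is $htm'$, which obeys the stated bound by \eqref{eq:t}.

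Let the subspaces $V_a$ have total dimension $s\le\delta Bm$. Let $M(z)$ have the columns $\nu_t(\omega^{ak+i})\otimes Z_{g_{a,i}}(z)v$, for all $a$ and $i$ and all $v$ in a basis of $V_a$. The nodes $\omega^{ak+i}$ are distinct. So Lemma~\ref{res:leading}, together with Proposition~\ref{res:spread} for the sets $S_a=\deg V_a$, shows that $M(z)$ has rank at least $(1-2/h)ks$.

The space $\sum_{a,i,j}P_{a,(i,j)}(V_a)$ is the direct sum over $j\in\zr h$ of the column spaces of the matrices $M(\omega^j)$. The entries of $M(z)$ have degree at most one, so by Lemma~\ref{res:evaluate} this space has dimension at least
\[
  (h-1)(1-2/h)\,ks\ge(1-3/h)\,h^4s\;.\qedhere
\]
\end{proof}

\subsection{Rank Condensers}

The condenser evaluates polynomials at runs of consecutive powers of $\omega$, as in~\cite{GK16,FG15}. In those works the length of a run is at least the dimension of the subspace. Here the runs have constant length, and the second part of Lemma~\ref{res:leading} replaces the Wronskian criterion for linear independence.

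\begin{proposition}\label{res:condenser}
For every integer $C\ge1$ there is an integer $C''$ such that the following holds. Let $h\ge C''$, $h^{-C}\le\delta\le1$, $N\ge h^{C''}$ and $D\ge1$, and let $\omega\in\F$ have order at least $Dh^{C''}$. Given $\omega$, there is an explicit average $(\le\delta N,\frac2h+\frac1{\delta D})$-rank condenser on $\F^N$ with $D$ seeds and output dimension at most $32\,\delta h^6N$.
\end{proposition}
\begin{proof}
\underline{Construction:} Take $C'$ from Proposition~\ref{res:spread}, and let $C'':=C'+4$. Put $B:=h^{C'}$ and $m:=\ceil{N/B}\ge h$, so that $N\le Bm\le2N$. Take $t$ and the maps $g_{a,i}$ from that proposition. By \eqref{eq:t}, the order of $\omega$ is at least $\max\{B,tD\}$.

Pad $v\in\F^N$ with zeros and write it as $(v_0,\ldots,v_{B-1})$, with blocks $v_a\in\F^m$. For $i\in\zr k$ define
\[
  f_{v,i}(x):=\sum_{a\in\zr B}x^a\cdot U_{g_{a,i}}v_a\ \in\ \F[x]^{2m'}\;.
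\]
For each seed $b\in\zr D$ define
\[
  E_b\,v:=\bigl(f_{v,i}(\omega^{bt+j})\bigr)_{i\in\zr k,\ j\in\zr{2t}}\;.
\]
The output dimension is $k\cdot2t\cdot2m'\le16\,\delta k^2Bm\le32\,\delta h^6N$.

\underline{Choosing $i$:} Let $V\subseteq\F^N$ have dimension $r\le\delta N$. Put
\[
  V_a:=\{v_a\ :\ v\in V\text{ and }v_{a'}=0\text{ for all }a'>a\}\subseteq\F^m\;.
\]
Lifting a basis of each $V_a$ to such vectors $v$ gives a basis of $V$, which we fix. In particular $\sum_a\dim V_a=r\le\delta Bm$. Let $\mu_i(y):=|\{a:y\in\bar g_{a,i}(\deg V_a)\}|$. By Proposition~\ref{res:spread},
\[
  \sum_i\sum_y\min\{\mu_i(y),t\}\ge\sum_y\min\Bigl\{\sum_i\mu_i(y),\ t\Bigr\}\ge(1-2/h)\,kr\;.
\]
Fix an $i$ with $\sum_y\min\{\mu_i(y),t\}\ge(1-2/h)r$. The second part of Lemma~\ref{res:leading}, with nodes $\omega^a$, gives
\begin{equation}\label{eq:graded}
  \dim\sum_a\nu_t(\omega^a)\otimes U_{g_{a,i}}(V_a)\ge(1-2/h)\,r\;.
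\end{equation}

\underline{The folded Wronskian:} Let $W(x)$ be the matrix that has, for each basis vector $v$ of $V$, the column
\[
  \bigl(f_{v,i}(\omega^jx)\bigr)_{j\in\zr t}=\sum_{a}x^a\cdot\nu_t(\omega^a)\otimes U_{g_{a,i}}v_a\;.
\]
If $v$ was lifted from $V_a$, then its column has degree at most $a$. Dividing each such column by $x^a$ gives a matrix over $\F[x^{-1}]$ of the same rank. Setting $x^{-1}=0$ cannot increase the rank, and it leaves a matrix whose columns span the space in \eqref{eq:graded}. Hence $W(x)$ has rank $R$ over $\F(x)$, where $(1-2/h)r\le R\le r$.

\underline{Evaluation:} For $j\in\zr t$, every row of $W(\omega^{bt+j})$ is a row of the matrix of $E_b|_V$ in our basis. So $\dim E_b(V)\ge\rank W(\omega^{bt+j})$. The $tD$ points $\omega^{bt+j}$ with $b\in\zr D$ and $j\in\zr t$ are distinct, and the entries of $W(x)$ have degree less than $B$. By Lemma~\ref{res:evaluate} and the bound $t\ge\delta B$,
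\[
  \frac1D\sum_b\dim E_b(V)\ge R-\frac{B}{tD}\,R\ge\Bigl(1-\frac2h-\frac1{\delta D}\Bigr)r\;.\qedhere
\]
\end{proof}

\section{Constructions of Dimension Expanders}\label{sec:expanders}

We first state the composition for general components.

\begin{lemma}\label{res:compose}
Let $E_0,\ldots,E_{D-1}\in\F^{m\times N}$ be an average $(\le r,\eps_1)$-rank condenser. Let the matrices $P_{a,j}\in\F^{n\times m}$ form a $(Dr,\eps_2)$-subspace packer with $D$ inputs and degree $\Delta$, where $\eps_2\le1$. Then every subspace $V\subseteq\F^N$ with $\dim V\le r$ satisfies
\[
  \dim\sum_{a,j}P_{a,j}E_a(V)\ge(1-\eps_1)(1-\eps_2)\,\Delta D\cdot\dim V\;.
\]
\end{lemma}
\begin{proof}
The subspaces $V_a:=E_a(V)$ have total dimension at most $Dr$ and at least $(1-\eps_1)D\dim V$. Apply the packer to them.
\end{proof}

We now choose parameters. For use in the next section, we record that the field enters the construction only through the value of $\omega$.

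\begin{theorem}\label{res:large-order}
There are absolute integer constants $L$ and $L'$ such that the following holds. Let $h\ge L'$, $h^L\le d\le h^{L+2}$, $n\ge h^{L'}$ and $N\le h^2n$. In time $\poly(n)$ one can construct $A_1(y),\ldots,A_d(y)\in\Z[y]^{n\times N}$ such that for every field $\F$, every $\omega\in\F$ of order at least $h^{L'}$, and every subspace $V\subseteq\F^N$,
\[
  \dim\sum_iA_i(\omega)(V)\ge(1-O(1/h))\cdot\min\{d\cdot\dim V,\ n\}\;.
\]
\end{theorem}
\begin{proof}
By deleting columns afterwards, we may assume that $N=h^2n$. Let $C'$ be the constant of Proposition~\ref{res:spread} for $C=13$, and put $L:=C'+4$. Let $C''$ be the constant of Proposition~\ref{res:condenser} for $C=L+2$. Take $L'\ge L+3+C''$ sufficiently large. Set
\[
  \delta:=h^{-13}\;,\qquad D:=\floor{d/h^4}\;,\qquad
  m:=\Bigl\lfloor\frac n{(1+\kappa'/h)\,\delta d}\Bigr\rfloor\;,\qquad
  \delta_1:=\frac m{32h^6N}\;.
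\]
Since $n/d\ge h$, we have $m\ge h$ and
\begin{equation}\label{eq:range}
  \floor{\delta m}\ge(1-O(1/h))\,n/d\;.
\end{equation}

\underline{The packer:} We have $D\ge h^{C'}$, and $\omega$ has order at least $d\ge kD$. Proposition~\ref{res:packer} with $B=D$ gives a $(D\delta m,3/h)$-packer with $D$ inputs from $\F^m$ and degree $h^4$. Its output dimension is at most $(1+\kappa'/h)\,\delta dm\le n$, and we pad it to $n$.

\underline{The condenser:} As $m=\Theta(h^{13}n/d)$, we have $\delta_1=\Theta(h^5/d)$. Hence $h^{-(L+2)}\le\delta_1\le1$ and $\delta_1D=\Theta(h)$. Also $N\ge h^{C''}$, and $\omega$ has order at least $Dh^{C''}$. Proposition~\ref{res:condenser} with density $\delta_1$ therefore gives an average $(\le\delta_1N,O(1/h))$-rank condenser with $D$ seeds. Its output dimension is at most $32\,\delta_1h^6N=m$, and we pad it to $m$. Note that $\delta_1N=m/(32h^6)\ge\delta m$.

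\underline{The composition:} Apply Lemma~\ref{res:compose} with $r=\delta m$. It gives $h^4D$ matrices, where $d-h^4\le h^4D\le d$, and we add zero matrices until there are exactly $d$. Every $V$ with $\dim V\le\delta m$ then has an image of dimension at least $(1-O(1/h))\,d\dim V$. A larger $V$ contains a subspace of dimension $\floor{\delta m}$, so by \eqref{eq:range} its image has dimension at least $(1-O(1/h))\,n$.

Finally, each entry of the packer and of the condenser is either zero or a power $\omega^e$ with $0\le e\le\poly(h)$. Neither the positions nor the exponents depend on $\F$ or $\omega$. Replacing $\omega$ by the variable $y$ before multiplying gives the matrices $A_i(y)$.
\end{proof}

\section{Constructions over Small Fields}\label{sec:small}

Theorem~\ref{res:large-order} needs an element of order $\poly(d)$, which exists in an extension of the prime field of degree $\ell=O(\log d)$. As in~\cite{FG15}, we write each output symbol in a basis of this extension, which multiplies the output dimension by $\ell$. We also multiply each map by every basis element. The number of maps, the output dimension, and the dimension of the image then all grow by the same factor $\ell$.

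\begin{construction}\label{con:descent}
Let $q$ be prime, and let $\K=\F_{q^\ell}$ have the basis $\beta_1,\ldots,\beta_\ell$ over $\F_q$, with coordinate map $\varphi:\K\to\F_q^\ell$. For $A\in\K^{n\times N}$, let $\varphi(A)\in\F_q^{\ell n\times N}$ be obtained by replacing each entry with its column of coordinates. Given $A_1,\ldots,A_d\in\K^{n\times N}$, define $A_{i,j}:=\varphi(\beta_jA_i)$ for $1\le i\le d$ and $1\le j\le\ell$.
\end{construction}

\begin{lemma}\label{res:descent}
In the setting of Construction~\ref{con:descent}, let $\F$ be an algebraically closed field of characteristic $q$. Then every subspace $V\subseteq\F^N$ satisfies
\[
  \dim\sum_{i,j}A_{i,j}(V)=\sum_{\tau}\dim\sum_i\tau(A_i)(V)\;,
\]
where $\tau$ ranges over the $\ell$ embeddings of $\K$ into $\F$, applied entrywise.
\end{lemma}
\begin{proof}
Distinct field embeddings are linearly independent, so the matrix $\Xi:=(\tau(\beta_j))_{\tau,j}\in\F^{\ell\times\ell}$ is invertible. For $\alpha\in\K$ we have $\Xi\,\varphi(\alpha)=(\tau(\alpha))_\tau$. Apply $\Xi$ to each group of $\ell$ output coordinates, and then sort the coordinates by $\tau$. This change of basis turns $A_{i,j}v$ into
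\[
  \bigl(\tau(\beta_j)\cdot\tau(A_i)v\bigr)_\tau\in(\F^n)^\ell\;.
\]
Fix $i$ and $v$, and let $j$ vary. Since $\Xi$ is invertible, these $\ell$ vectors have the same span as the $\ell$ vectors that equal $\tau(A_i)v$ in a single block $\tau$ and vanish elsewhere. Hence $\sum_{i,j}A_{i,j}(V)$ becomes $\bigoplus_\tau\sum_i\tau(A_i)(V)$.
\end{proof}

We can now prove the results stated in Section~\ref{sec:overview-exp}.

\begin{proof}[Proof of Theorem~\ref{res:main}]
Take $L$ and $L'$ from Theorem~\ref{res:large-order}. Put $c:=\frac1{2(L+2)}$ and $h:=\floor{d^{1/(L+1)}}$. If $C_0$ is large enough, then $h$ exceeds any prescribed absolute constant, $h^{L+1}\le d\le h^{L+2}$, and $n\ge h^{L'+1}$. Also $d^c\le\sqrt h$. Thus $N\le hn$, and it suffices to prove the bound with $1-O(1/h)$ in place of $1-d^{-c}$.

If $\F$ has characteristic zero, apply Theorem~\ref{res:large-order} with $\omega=2$.

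Now let $\F$ have characteristic $q>0$. Put $X:=h^{L'}$, let $\ell$ be least such that $q^\ell>X^2$, and let $\K:=\F_{q^\ell}$. Then $\ell=O(\log h)\le h/2$. Either $\ell=1$, or $|\K|\le X^4$ and $\K$ can be constructed by exhaustive search. Fewer than $X^2$ elements of $\K$ have order less than $X$. So by testing $X^2$ nonzero elements we find an $\omega\in\K$ of order at least $X$.

Put $d_0:=\floor{d/\ell}$ and $n_0:=\floor{n/\ell}\ge n/h$. Then $h^L\le d_0\le h^{L+2}$, $n_0\ge h^{L'}$ and $N\le h^2n_0$. Theorem~\ref{res:large-order} gives matrices $A_1(y),\ldots,A_{d_0}(y)\in\Z[y]^{n_0\times N}$. Apply Construction~\ref{con:descent} to the matrices $A_i(\omega)$. This yields $\ell d_0\le d$ matrices $A_{i,j}$ over $\F_q$, each with $\ell n_0\le n$ rows. We pad with zero rows and zero matrices. The result is explicit, and it depends on $\F$ only through $q$.

Extending scalars does not change dimensions, so for the analysis we may assume that $\F$ is algebraically closed. For every embedding $\tau:\K\to\F$ we have $\tau(A_i(\omega))=A_i(\tau(\omega))$, and $\tau(\omega)$ has the same order as $\omega$. Theorem~\ref{res:large-order} therefore applies to each of the $\ell$ summands in Lemma~\ref{res:descent}. For every $V\subseteq\F^N$ we obtain
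\[
  \dim\sum_{i,j}A_{i,j}(V)\ge(1-O(1/h))\min\{\ell d_0\dim V,\ \ell n_0\}\ge(1-O(1/h))\min\{d\dim V,\ n\}\;,
\]
where the last step uses $\ell d_0\ge d-h$ and $\ell n_0\ge n-h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{res:main-cor}]
Apply Theorem~\ref{res:main} with $N=n$ and
\[
  d:=\bigl\lceil\max\{C_0,\ 2^{1/c},\ (1-\eta)^{-1/c},\ \alpha+2\alpha^{1-c}\}\bigr\rceil\;.
\]
Put $\gamma:=d^{-c}$, so that $\gamma\le\min\{1/2,\,1-\eta,\,\alpha^{-c}\}$. Then $d\ge\alpha(1+2\gamma)\ge\alpha/(1-\gamma)$, which gives $(1-\gamma)d\ge\alpha$. If $\dim V\le\eps n$, then also $(1-\gamma)n\ge\eta n\ge\alpha\dim V$. Hence $(1-\gamma)\min\{d\dim V,n\}\ge\alpha\dim V$.
\end{proof}

\section{Open Questions}

\begin{enumerate}
\item Random maps expand subspaces of dimension up to $n/(2d)$ by a factor $d-O(1)$, while we obtain $d-d^{1-c}$. Can a constant additive loss be achieved explicitly?

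\item Theorem~\ref{res:main} allows an imbalance $N/n\le d^c$. Can it be raised to $\Omega(\gamma d)$ over $\F_2$, while keeping expansion $(1-\gamma)d$?

\item Is there an elementary proof of Proposition~\ref{res:disc-mixing}? It is our only use of automorphic forms, so such a proof would make the whole construction elementary.
\end{enumerate}

\begin{thebibliography}{CRVW02}

\bibitem[BISW04]{BISW04} B.~Barak, R.~Impagliazzo, A.~Shpilka and A.~Wigderson. Unpublished work, 2004, as cited in~\cite{FG15}.

\bibitem[BR94]{BR94} M.~Bellare and J.~Rompel. Randomness-efficient oblivious sampling. In \emph{FOCS}, 1994.

\bibitem[BISG17]{BISG17} R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy. Local spectral gap in simple Lie groups and applications. \emph{Invent. Math.} 208, 2017. arXiv:1503.06473.

\bibitem[BY13]{BY13} J.~Bourgain and A.~Yehudayoff. Expansion in $\SL_2(\R)$ and monotone expanders. \emph{Geom. Funct. Anal.} 23, 2013.

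\bibitem[CDG26]{CDG26} G.~Cohen, D.~Doron and N.~Goldgraber. Algebraic-geometric Parvaresh--Vardy subspace designs and rank condensers. arXiv:2609.32834, 2026.

\bibitem[COU01]{COU01} L.~Clozel, H.~Oh and E.~Ullmo. Hecke operators and equidistribution of Hecke points. \emph{Invent. Math.} 144, 2001.

\bibitem[CRT23]{CRT23} I.~Cohen, R.~Roth and A.~Ta-Shma. HDX condensers. In \emph{FOCS}, 2023.

\bibitem[CRVW02]{CRVW02} M.~Capalbo, O.~Reingold, S.~Vadhan and A.~Wigderson. Randomness conductors and constant-degree lossless expanders. In \emph{STOC}, 2002.

\bibitem[Dri84]{Dri84} V.~G. Drinfeld. Finitely additive measures on $S^2$ and $S^3$, invariant with respect to rotations. \emph{Funct. Anal. Appl.} 18, 1984.

\bibitem[DS11]{DS11} Z.~Dvir and A.~Shpilka. Towards dimension expanders over finite fields. \emph{Combinatorica} 31, 2011.

\bibitem[DW10]{DW10} Z.~Dvir and A.~Wigderson. Monotone expanders: constructions and applications. \emph{Theory of Computing} 6, 2010.

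\bibitem[FG15]{FG15} M.~A. Forbes and V.~Guruswami. Dimension expanders via rank condensers. In \emph{RANDOM}, 2015. arXiv:1411.7455.

\bibitem[GGH26]{GGH26} R.~Goyal, V.~Guruswami and J.-T. Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218, 2026.

\bibitem[GK16]{GK16} V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica} 36, 2016.

\bibitem[GM03]{GM03} D.~Goldstein and A.~Mayer. On the equidistribution of Hecke points. \emph{Forum Math.} 15, 2003.

\bibitem[Gol24]{Gol24} L.~Golowich. New explicit constant-degree lossless expanders. In \emph{SODA}, 2024.

\bibitem[GRSZ26]{GRSZ26} Z.~Guo, R.~Raj, C.~Shangguan and Z.~Zhang. Explicit rank extractors and subspace designs via function fields, with applications to strong blocking sets. arXiv:2604.13431, 2026.

\bibitem[GRX21]{GRX21} V.~Guruswami, N.~Resch and C.~Xing. Lossless dimension expanders via linearized polynomials and subspace designs. \emph{Combinatorica} 41, 2021. Preliminary version in \emph{CCC}, 2018.

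\bibitem[GW97]{GW97} O.~Goldreich and A.~Wigderson. Tiny families of functions with random properties: a quality-size trade-off for hashing. \emph{Random Structures \& Algorithms} 11, 1997.

\bibitem[GXY18]{GXY18} V.~Guruswami, C.~Xing and C.~Yuan. Subspace designs based on algebraic function fields. \emph{Trans. Amer. Math. Soc.} 370, 2018. arXiv:1704.05992.

\bibitem[JR26]{JR26} U.~Jezernik and M.~Reineke. Optimality of finite field dimension expanders. arXiv:2610.32394, 2026.

\bibitem[KS03]{KS03} H.~Kim and P.~Sarnak. Refined estimates towards the Ramanujan and Selberg conjectures. Appendix~2 to H.~Kim, Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$, \emph{J. Amer. Math. Soc.} 16, 2003.

\bibitem[LPS86]{LPS86} A.~Lubotzky, R.~Phillips and P.~Sarnak. Hecke operators and distributing points on the sphere I. \emph{Comm. Pure Appl. Math.} 39, 1986.

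\bibitem[LZ08]{LZ08} A.~Lubotzky and E.~Zelmanov. Dimension expanders. \emph{J. Algebra} 319, 2008.

\bibitem[Rei22]{Rei22} M.~Reineke. Dimension expanders via quiver representations. arXiv:2202.07334, 2022.

\bibitem[RVW02]{RVW02} O.~Reingold, S.~Vadhan and A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. \emph{Ann. of Math.} 155, 2002. The extractors appear in the preliminary version, \emph{FOCS}, 2000.

\end{thebibliography}

\end{document}
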